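\documentclass[10pt,a4paper]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{main}{Theorem} \renewcommand{\themain}{\Roman{main}}
\newtheorem{theo}{Theorem} \newtheorem*{theo*}{Theorem}
\newtheorem{prop}{Proposition} \newtheorem{lem}{Lemma} \newtheorem{cor}{Corollary}
\newtheorem*{que}{Question}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\Spec}{Spec}

\title{Resolution up to Quotient Singularities for Varieties over Perfect Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

The purpose of this paper is to prove the following result.

\begin{main}\label{th:I}
Let $k$ be a perfect field of characteristic $p>0$ and let $X$ be a projective variety over $k$. There are a smooth projective variety $Y$ over $k$, a finite group $G$ acting on $Y$, and a birational morphism $Y/G\to X$.
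\end{main}

There is no restriction on $p$ or on the dimension. De Jong proved this statement with a purely inseparable morphism in place of a birational one. We remove the inseparable extension by means of an explicit family of curves in affine space. Its members agree to high order at infinity, so a given \'etale cover has the same ramification on all of them.

Our morphism can be taken to be an isomorphism near any finite set of smooth points of $X$. We do not answer the following stronger question.

\begin{que}
Can $Y/G\to X$ be chosen to be an isomorphism over the whole smooth locus of $X$?
\end{que}

\begin{center} - - - \end{center}

Throughout, $k$ is a perfect field of characteristic $p>0$. A \emph{variety} is an integral separated scheme of finite type over $k$; it need not be geometrically integral. An \emph{alteration} is a proper, surjective, generically finite morphism of varieties. A \emph{cover} is a finite \'etale morphism of varieties, so covers are connected.

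Let a finite group $G$ act on a smooth variety $W$. A \emph{good compactification of $(W,G)$} is a smooth projective variety $Y$ containing $W$ as an open subset, such that
\begin{enumerate}
\item the action of $G$ extends to $Y$;
\item $Y\setminus W$ is a simple normal crossings divisor which is \emph{$G$-strict}: distinct components in the same $G$-orbit are disjoint.
\end{enumerate}

In Theorem \ref{th:I} we may suppose that $G$ acts faithfully. The theorem then says that $X$ has a smooth alteration $Y$ such that $k(Y)/k(X)$ is Galois and the Galois group acts on $Y$. It also says that $X$ is resolved, birationally, by the smooth proper Deligne--Mumford stack $[Y/G]$. The stabilizers may have order divisible by $p$, so this does not give a resolution by a smooth variety.

\begin{center} - - - \end{center}

Singularities can be resolved in characteristic zero by Hironaka \cite{Hir}, and in dimension at most three by work culminating in that of Cossart and Piltant \cite{CP}. For recent work in large characteristic we refer to the report of Perry and Schreieder \cite{PS}. In arbitrary dimension and characteristic, the basic results are those of de Jong (see \cite[Theorems 4.1 and 7.3]{dJ96}, \cite[Theorem 5.13 and Corollary 5.15]{dJ97} and the survey \cite{AO}).

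\begin{theo*}[A. J. de Jong, 1996, 1997]
Let $X$ be a projective variety over a perfect field $k$.
\begin{enumerate}
\item There is an alteration $Y\to X$ with $Y$ smooth and $k(Y)/k(X)$ separable.
\item There is an alteration $Y\to X$ with $Y$ smooth, invariant under a finite group $G$ acting on $Y$, such that $k(Y)^G/k(X)$ is purely inseparable.
\end{enumerate}
\end{theo*}

This leaves open whether the two conclusions can be reached together, that is, whether every variety has a modification with only quotient singularities. Taking a Galois closure in the first statement destroys smoothness.

Gabber \cite{IT} and Temkin \cite{Tem17} refined the first statement by controlling the primes that divide the degree. Bhatt and Snowden \cite{BS} made the alteration \'etale over a prescribed smooth point. These alterations need not be Galois. For a single valuation, Knaf and Kuhlmann \cite{KK} obtained local uniformization in a Galois extension, and Temkin \cite{Tem13} obtained it in a purely inseparable one. Theorem \ref{th:I} gives one Galois extension and one model that serve for all valuations. To our knowledge, it was previously available only in cases where resolution itself is known.

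\begin{center} - - - \end{center}

We deduce Theorem \ref{th:I} from a statement in which nothing is changed over an open set, apart from passing to an \'etale cover.

\begin{main}\label{th:II}
Let $U$ be an affine variety that admits an \'etale morphism to $\A^n$, $n\geq1$. Let $V\to U$ be a cover and let $\varphi:V\to M$ be a morphism to a projective $k$-scheme. There are a Galois cover $W\to U$ with group $G$, factoring through $V$, and a good compactification $Y$ of $(W,G)$ such that $W\to V\to M$ extends to $Y$.
\end{main}

Every smooth variety is a union of open sets $U$ of this kind. Thus, locally for the Zariski topology, the Galois covers that have a good compactification are cofinal among all covers.

\begin{center} - - - \end{center}

As in de Jong's work, we fibre by curves, extend the family to a stable curve, and use induction on the base. To keep the action of the group, the fibration has to be defined by invariant functions. The points at infinity of the generic fibre may then be inseparable over the base, and no separable base change repairs this.

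For example, consider the cover of the plane with coordinates $x_0,x_1$ given by
$$ y_1^p-y_1=x_0^{p+1},\qquad y_2^p-y_2=x_1x_0^p , $$
and a linear projection $u=x_1-\lambda x_0$ with $\lambda\in k$. The function $y=y_2-\lambda^{1/p}y_1$ satisfies
$$ y^p-y=ux_0^p+(\lambda^{1/p}-\lambda)y_1 . $$
At a pole of $x_0$ on the generic fibre, $y_1/x_0^p$ vanishes. Hence the residue of $y/x_0$ is a $p$-th root of $u$, whatever the value of $\lambda$.

We use curves of high degree instead of lines. For $n\geq 2$ and a power $q\geq3$ of $p$, define $f_q:\A^n\to\A^{n-1}$, $(x_0,\dots,x_{n-1})\mapsto(u_1,\dots,u_{n-1})$, by
\begin{equation}\label{eq:f}
u_i=x_i^q-x_0^{q-1}x_i+x_{i-1},\qquad i=1,\dots,n-1 .
\end{equation}

\begin{main}\label{th:III}
Let $V\to\A^n$ be a cover, $n\geq2$. For every sufficiently large power $q$ of $p$, its composition with $f_q$ extends to a smooth projective morphism $C\to\A^{n-1}$ of relative dimension one, where $C$ is a variety containing $V$ as an open subset. The reduced complement $C\setminus V$ is finite and \'etale over $\A^{n-1}$, and every automorphism of $V$ over $\A^n$ extends to $C$.
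\end{main}

Up to Stein factorization, this is an elementary fibration in the sense of Artin \cite{Art}, over the whole affine space. The closest earlier result is Achinger's Bertini theorem \cite{Ach}. Given a local system on $\A^n$, he finds a non-linear projection along which its direct images are locally constant. The idea of adapting a non-linear projection to a wild cover comes from there. Theorem \ref{th:III} controls the compactified cover itself, which is what the induction requires.

\begin{center} - - - \end{center}

Section \ref{se:prelim} collects the known results that we use. In Section \ref{se:trunc} we show that the pull-back of a cover near infinity depends only on a truncation of the morphism. The order of truncation depends on the cover alone, while the fibres of $f_q$ agree up to order $q$. This gives Theorem \ref{th:III} in Section \ref{se:fib}. Sections \ref{se:ind} and \ref{se:good} contain the inductive proof of Theorem \ref{th:II}. In Section \ref{se:final} we derive a refined form of Theorem \ref{th:I}.

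\section{Preliminaries}\label{se:prelim}

\subsection{Extension of morphisms}

\begin{lem}\label{le:lift}
Let $W$ be a dense open subset of a normal variety $Y$, and let $\rho:M'\to M$ be a finite morphism of $k$-schemes. If $\varphi:W\to M'$ is a morphism such that $\rho\circ\varphi$ extends to $Y$, then $\varphi$ extends to $Y$.
\end{lem}

\begin{proof}
The reduced closure of the graph of $\varphi$ in $Y\times_M M'$ is finite and birational over $Y$. Hence it is isomorphic to $Y$.
\end{proof}

\subsection{Stable curves}

Fix $g\geq0$ and $r\geq3$. We use three standard facts about $r$-pointed curves of genus $g$ (see \cite{Knu}, \cite{Del} and \cite[2.23, 2.24]{dJ96}).

\begin{enumerate}
\item[(C1)] There are a projective $k$-scheme $\mathcal M$ and a stable pointed curve over it with the following property. Any smooth proper pointed curve over a normal variety $B_0$ becomes, over some cover $B_1\to B_0$, the pull-back of this curve by a morphism $B_1\to\mathcal M$. (One takes the compactified moduli scheme with level $\ell$ structure, for a prime $\ell\geq 3$ different from $p$.)
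\item[(C2)] The scheme of isomorphisms between two stable pointed curves is finite over the base. Thus, over a normal variety, an isomorphism given on a dense open subset extends uniquely.
\item[(C3)] A stable pointed curve is flat and projective over its base, and its sections are disjoint and lie in the smooth locus. At a node it is given, \'etale locally, by an equation $\xi\eta=a$, where $a$ is a function on the base.
\end{enumerate}

\subsection{Toroidal pairs}

A \emph{toroidal pair} $(Y_0,T_0)$ is a normal variety with a reduced divisor which is \'etale locally a toric variety with its boundary. Over $k$ this is the same as a logarithmically regular pair. A fractional ideal is \emph{toroidal} if it is \'etale locally generated by monomials. Invertible fractional ideals that are trivial outside $T_0$ are toroidal.

We use the following facts, which hold in every characteristic (see \cite{Niz} and, for functoriality, \cite[Expos\'e VIII, \S3.4]{IT}). The normalized blow-up of a toroidal ideal, with the preimage of $T_0$, is a toroidal pair, and it is described \'etale locally by a subdivision of cones. Every toroidal pair has a canonical sequence of such blow-ups, to which its automorphisms lift, ending in a smooth variety with a normal crossings divisor.

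\begin{lem}\label{le:toroidal}
Let a finite group $G$ act on a projective toroidal pair $(Y_0,T_0)$. Let $\mathfrak a_1,\mathfrak a_2$ be $G$-invariant invertible fractional ideals, trivial outside $T_0$. There is a $G$-equivariant birational morphism $Y\to Y_0$ such that
\begin{enumerate}
\item $Y$ is smooth and projective, and the reduced preimage of $T_0$ is a $G$-strict simple normal crossings divisor;
\item $(\mathfrak a_1+\mathfrak a_2)\OO_Y$ is invertible;
\item $Y\to Y_0$ is an isomorphism outside the singular loci of $Y_0$ and $T_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Take the normalized blow-up of $\mathfrak a_1+\mathfrak a_2$ and then the canonical resolution. Next blow up the strict transforms of the strata of the divisor, in order of increasing dimension. The divisor becomes simple and $G$-strict, since the components arising from strata of the same dimension are smooth and disjoint. Every step is equivariant and is given by a subdivision. Outside the singular loci of $Y_0$ and $T_0$ the cones have dimension at most one, so they are not subdivided.
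\end{proof}

\section{Truncation of \'etale covers}\label{se:trunc}

The next statement is a form of Krasner's Lemma, in the spirit of Elkik \cite{Elk}. We include the proof because we need the bound to be independent of $S$, $\alpha$ and $\beta$.

\begin{lem}[Truncation]\label{le:trunc}
Let $A$ be a Noetherian domain, let $0\neq w\in A$, and let $E$ be a finite \'etale $A[1/w]$-algebra. There is an integer $N$ with the following property. Let $S$ be a Noetherian ring and let $\alpha,\beta:A\to S$ be homomorphisms sending $w$ to the same element, again denoted $w$. If $S$ is $w$-adically complete and $\alpha\equiv\beta \bmod w^NS$, then
$$ E\otimes_{A,\alpha}S\simeq E\otimes_{A,\beta}S $$
as $S[1/w]$-algebras.
\end{lem}

\begin{proof}
By \cite[Tag 00U9]{St} we can write
$$ E=A[1/w][y_1,\dots,y_m]/(g_1,\dots,g_m) $$
with Jacobian matrix invertible over $E$. Let $\boldsymbol b=(b_1,\dots,b_m)$ be the image of $\boldsymbol y$ in $E$. After multiplying the variables and the equations by powers of $w$, we may assume that the $b_j$ are integral over $A$ and that $g_i\in A[\boldsymbol y]$. Then $E_0=A[\boldsymbol b]$ is finite over $A$ and $E_0[1/w]=E$. If $J=(\partial g_i/\partial y_j)$, there are $c\geq0$ and a matrix $L$ over $E_0$ with $J(\boldsymbol b)L=w^cI$. We take $N=2c+1$.

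Put $S'=E_0\otimes_{A,\alpha}S$. This ring is finite over $S$, hence $w$-adically complete. Write $\boldsymbol g^\alpha,\boldsymbol g^\beta,J^\beta$ for the result of applying $\alpha$ or $\beta$ to the coefficients. In $S'$ we have $\boldsymbol g^\alpha(\boldsymbol b)=0$. Therefore
$$ \boldsymbol g^\beta(\boldsymbol b)=w^{2c+1}\boldsymbol e ,\qquad J^\beta(\boldsymbol b)L=w^c(I+w^{c+1}L') $$
for some vector $\boldsymbol e$ and matrix $L'$ over $S'$. The matrix $L_1=L(I+w^{c+1}L')^{-1}$ satisfies $J^\beta(\boldsymbol b)L_1=w^cI$. Taylor's formula gives
$$ \boldsymbol g^\beta(\boldsymbol b+w^{c+1}L_1\boldsymbol v)=w^{2c+1}\big(\boldsymbol e+\boldsymbol v+w\,\boldsymbol Q(\boldsymbol v)\big), $$
where $\boldsymbol Q$ is a vector of polynomials over $S'$. The map $\boldsymbol v\mapsto-\boldsymbol e-w\,\boldsymbol Q(\boldsymbol v)$ is a $w$-adic contraction, so it has a fixed point. We obtain $\boldsymbol b'\in (S')^m$ with
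$$ \boldsymbol g^\beta(\boldsymbol b')=0,\qquad \boldsymbol b'\equiv\boldsymbol b \bmod w . $$

Thus $\boldsymbol y\mapsto\boldsymbol b'$ defines a homomorphism of $S[1/w]$-algebras
$$ E\otimes_{A,\beta}S\longrightarrow S'[1/w]=E\otimes_{A,\alpha}S . $$
Since $S[\boldsymbol b']+wS'=S'$, Nakayama's Lemma gives $S[\boldsymbol b']=S'$, and the homomorphism is surjective. Both sides are projective $S[1/w]$-modules of the same constant rank, so it is bijective.
\end{proof}

\section{Fibrations adapted to a cover}\label{se:fib}

In this section $n\geq2$, and $q\geq3$ is a power of $p$.

\subsection{The family of curves}

Take homogeneous coordinates $X_0,\dots,X_n$ on $\PP^n$ with $x_i=X_i/X_n$, and put
$$ F_i=X_i^q-X_0^{q-1}X_i+X_{i-1}X_n^{q-1},\qquad i=1,\dots,n-1 . $$
Let $P\subset\PP^n\times\A^{n-1}$ be the closed subscheme defined by the equations $F_i=u_iX_n^q$. Its open subset $X_n\neq0$ is the graph of $f_q$, which we identify with $\A^n$.

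The forms $X_0,X_n,F_1,\dots,F_{n-1}$ have no common zero. Hence the points at infinity of $P$ all lie in the affine chart $P^\circ=P\cap\{X_0\neq0\}$. With $w=X_n/X_0$, $z_i=X_i/X_0$ and $z_0=1$, the equations of $P^\circ$ are
\begin{equation}\label{eq:chart}
z_i^q-z_i+w^{q-1}z_{i-1}=w^qu_i,\qquad i=1,\dots,n-1 .
\end{equation}

\begin{lem}\label{le:family}
The following properties hold.
\begin{enumerate}
\item $P^\circ$ is \'etale over $\Spec k[\boldsymbol u,w]$.
\item $P$ is a variety, smooth and projective over $\A^{n-1}$. Its geometric fibres are connected curves with $q^{n-1}$ points at infinity.
\item The hyperplane $\{x_0=1\}\subset\A^n$ is finite and \'etale over $\A^{n-1}$.
\item $\Phi=[X_n^q:F_1:\dots:F_{n-1}:(X_0-X_n)^q]$ is a finite morphism $\PP^n\to\PP^n$.
\end{enumerate}
\end{lem}

\begin{proof}
The Jacobian matrix of \eqref{eq:chart} with respect to $z_1,\dots,z_{n-1}$ is triangular, with diagonal entries $-1$. This proves the first assertion, and shows that $P^\circ$ is smooth over $\A^{n-1}$.

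The rest of $P$ is the hyperplane $x_0=0$ of $\A^n$. From \eqref{eq:f} we get
$$ du_i=-x_0^{q-1}dx_i+x_0^{q-2}x_i\,dx_0+dx_{i-1} . $$
As $q\geq3$, this equals $dx_{i-1}$ where $x_0=0$. So $f_q$ is smooth there as well. By the first assertion $\A^n$ is dense in $P$, so $P$ is a variety. The geometric fibres are complete intersection curves in $\PP^n$, hence connected. Their points at infinity are the solutions of $z_i^q=z_i$.

On $x_0=1$, the equations $u_i=x_i^q-x_i+x_{i-1}$ form a tower of Artin--Schreier covers. This proves the third assertion. The last one holds because the forms defining $\Phi$ have no common zero.
\end{proof}

Consider the \'etale $k$-algebra $\Lambda=k[z_1,\dots,z_{n-1}]/(z_i^q-z_i)_i$. The divisor $w=0$ of $P^\circ$ is $\Spec\Lambda[\boldsymbol u]$. By the first assertion of Lemma \ref{le:family}, the $w$-adic completion of $\OO(P^\circ)$ is
$$ S=\Lambda[\boldsymbol u][[w]] . $$
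Let $\zeta_i(\boldsymbol u,w)\in S$ be the image of $z_i$. Modulo $w^q$, the tuples $\boldsymbol\zeta(\boldsymbol u,w)$ and $\boldsymbol\zeta(0,w)$ solve the same \'etale system \eqref{eq:chart}, and they agree modulo $w$. By uniqueness in Hensel's Lemma,
\begin{equation}\label{eq:contact}
\zeta_i(\boldsymbol u,w)\equiv\zeta_i(0,w)\mod w^qS .
\end{equation}

\subsection{Constancy at infinity}

We now prove Theorem \ref{th:III}. Let $V\to\A^n$ be a cover. Let $A=k[w,z_1,\dots,z_{n-1}]$ be the coordinate ring of the chart $X_0\neq0$ of $\PP^n$. The restriction of $V$ to $\{x_0\neq0\}=\Spec A[1/w]$ is given by a finite \'etale algebra $E$. Neither $A$ nor $E$ depends on $q$. Let $N$ be the integer of Lemma \ref{le:trunc}, and take
$$ q\geq\max\{N,3\} . $$

Let $C$ be the normalization of $P$ in $k(V)$. It is finite over $P$, hence projective over $\A^{n-1}$. The preimage of $\A^n$ in $C$ is $V$, which is smooth over $\A^{n-1}$ by Lemma \ref{le:family}. The automorphisms of $V$ over $\A^n$ act on $C$. It remains to study $C$ along the reduced complement $C_\infty=C\setminus V$.

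Define $k[w]$-homomorphisms $\alpha,\beta:A\to S$ by
$$ \alpha(z_i)=\zeta_i(0,w),\qquad\beta(z_i)=\zeta_i(\boldsymbol u,w) . $$
By \eqref{eq:contact} and Lemma \ref{le:trunc},
\begin{equation}\label{eq:iso}
E\otimes_{A,\beta}S\simeq E\otimes_{A,\alpha}S .
\end{equation}
We compute the integral closure of $S$ in each side.

Let $C^\circ\subset C$ be the preimage of $P^\circ$. Since $\OO(P^\circ)$ is excellent, normalization commutes with its completion \cite[7.8.3]{EGA}. So the integral closure of $S$ in the left side of \eqref{eq:iso} is the $w$-adic completion of $\OO(C^\circ)$.

The homomorphism $\alpha$ factors through $\Lambda[[w]]$. The algebra $E\otimes_{A,\alpha}\Lambda[[w]]$ is finite and \'etale over $k((w))$. As $k$ is perfect, it is a product of fields $k_j((s_j))$, with $k_j/k$ finite and separable. The integral closure of $\Lambda[[w]]$ in it is $R=\prod_jk_j[[s_j]]$, a finite $\Lambda[[w]]$-module. Therefore
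\begin{equation}\label{eq:completion}
R\otimes_{\Lambda[[w]]}S=\prod_j k_j[\boldsymbol u][[s_j]] .
\end{equation}
This ring is regular and finite over $S$, and inverting $w$ in it gives the right side of \eqref{eq:iso}. So it is the integral closure of $S$ in that side.

We conclude that \eqref{eq:completion} is the $w$-adic completion of $\OO(C^\circ)$, as a $k[\boldsymbol u,w]$-algebra. In each factor, $w$ is a unit times a positive power of $s_j$. Hence
$$ C_\infty=\coprod_j\Spec k_j[\boldsymbol u] $$
is finite and \'etale over $\A^{n-1}$. Moreover, at a closed point of $C_\infty$, the completed local ring of $C$ is a power series ring in one variable over that of $C_\infty$, compatibly with the map to $\A^{n-1}$. Thus $C\to\A^{n-1}$ is smooth along $C_\infty$. This proves Theorem \ref{th:III}. \qed

\section{Reduction to the affine space. Induction structure}\label{se:ind}

\subsection{Finite \'etale projections}

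Adding $p$-th powers to the components of an \'etale morphism can make it finite. This device is used by Kedlaya \cite{Ked} and Achinger \cite{Ach}. We need a version that keeps track of a compactification.

\begin{lem}\label{le:projection}
Let $U$ be an affine variety admitting an \'etale morphism to $\A^n$, $n\geq 1$, and let $\psi:U\to M$ be a morphism to a projective $k$-scheme. There are a projective compactification $\overline U$ of $U$ to which $\psi$ extends, and a finite morphism $t:\overline U\to\PP^n$, such that $t^{-1}(\A^n)=U$ and $t|_U$ is \'etale.
\end{lem}

\begin{proof}
Embed $M$ in a projective space. Then $\psi$ is given by a finite-dimensional space $H_1$ of sections generating an invertible sheaf $\mathcal L$. As $U$ is affine, $\mathcal L^{-1}$ is generated by a finite-dimensional space of sections $H_2$. The product $H_1H_2\subset\OO(U)$ generates the unit ideal. So there is a finite-dimensional space $H_3\subset\OO(U)$ such that $H_1H_2H_3$ contains $1$ and a system of generators of the algebra $\OO(U)$.

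A basis $1,y_1,\dots,y_m$ of $H_1H_2H_3$ embeds $U$ as a closed subvariety of $\A^m$. Let $\overline U$ be its closure in $\PP^m$. By the Segre embedding, $\overline U$ is also the closure of $U$ in $\PP(H_1)\times\PP(H_2)\times\PP(H_3)$. The first projection shows that $\psi$ extends to $\overline U$.

The hyperplane section $\overline U\setminus U$ has dimension $n-1$. By prime avoidance, there are forms $h_1,\dots,h_n\in k[y_1,\dots,y_m]$ of a common degree $d\geq 1$ with no common zero on it. Let $\tau_1,\dots,\tau_n$ be polynomials defining an \'etale morphism $U\to\A^n$. Take $e\geq1$ with $p^ed>\deg\tau_i$ for all $i$, and put
$$ t_i=\tau_i+h_i^{p^e} . $$
The homogenizations of $1,t_1,\dots,t_n$ in degree $p^ed$ have no common zero on $\overline U$. They define a morphism $t:\overline U\to\PP^n$ with $t^{-1}(\A^n)=U$. It is finite because $t^*\OO(1)$ is ample, and it is \'etale on $U$ because $dt_i=d\tau_i$.
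\end{proof}

\subsection{Induction procedure}

For $n\geq 1$ consider the following statements.

\begin{description}
\item[$T_1(n)$:] For every cover $V\to\A^n$, there are a Galois cover $W\to\A^n$ with group $G$, factoring through $V$, and a good compactification $Y$ of $(W,G)$ such that $W\to\A^n$ extends to a morphism $Y\to\PP^n$.
\item[$T_2(n)$:] Theorem \ref{th:II} holds in dimension $n$.
\end{description}

To prove $T_1(1)$, take for $W$ the Galois closure of $V$ and for $Y$ the normalization of $\PP^1$ in $k(W)$. It is smooth because $k$ is perfect.

\begin{prop}\label{pr:T1T2}
$T_1(n)$ implies $T_2(n)$.
\end{prop}

\begin{proof}
Let $U,V,\varphi,M$ be as in Theorem \ref{th:II}. We may assume that $V\to U$ is Galois, with group $\Gamma$. Replacing $M$ by its product with a projective compactification of $V$, we may also assume that $\varphi$ is an immersion. Let $\overline V$ be the closure of the image of
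$$ (\varphi\circ\gamma)_{\gamma\in\Gamma}:V\longrightarrow\prod_{\gamma\in\Gamma}M . $$
It is a projective compactification of $V$ to which both $\varphi$ and the action of $\Gamma$ extend. The quotient $\overline V/\Gamma$ is a projective compactification of $U$.

Apply Lemma \ref{le:projection} to the inclusion $U\to\overline V/\Gamma$, and then apply $T_1(n)$ to the cover $V\to U\xrightarrow{t}\A^n$. We get a cover $W\to V$, Galois over $\A^n$, with a good compactification $Y$. Then $W\to U$ is Galois. Its group $G$ is a subgroup of the group of $W\to\A^n$, so $Y$ is a good compactification of $(W,G)$.

By Lemma \ref{le:lift} for the finite morphism $t$, the morphism $W\to\overline U$ extends to $Y$. Hence so does $W\to\overline V/\Gamma$. By Lemma \ref{le:lift} again, $W\to\overline V$ extends to $Y$, and therefore so does $W\to M$.
\end{proof}

Thus Theorem \ref{th:II} will follow from the implication $T_2(n-1)\Rightarrow T_1(n)$ for $n\geq2$.

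\section{Getting good compactifications}\label{se:good}

In this section $n\geq2$. We assume $T_2(n-1)$ and prove $T_1(n)$. Let $V\to\A^n$ be a cover. We may suppose that it is Galois, with group $\Gamma$. Choose $q$ and $C\to P\to\A^{n-1}$ as in Section \ref{se:fib}.

\subsection{The pointed curve}

Let $C_1\subset V$ be the preimage of $\{x_0=1\}$. By Lemma \ref{le:family} and Theorem \ref{th:III}, the $\Gamma$-stable divisor
$$ D=C_\infty\sqcup C_1\subset C $$
is finite and \'etale over $\A^{n-1}$.

Let $C\to B_0\to\A^{n-1}$ be the Stein factorization. Since $C$ is smooth and proper over $\A^{n-1}$, the morphism $B_0\to\A^{n-1}$ is a cover, and $C\to B_0$ is a smooth proper curve with connected geometric fibres of constant genus $g$. The divisor $D$ is finite and \'etale over $B_0$, of some degree $r$. Each geometric fibre of $C\to B_0$ maps onto a geometric fibre of $P$, so $r\geq q^{n-1}\geq3$.

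Over a cover of $B_0$, the divisor $D$ splits into $r$ disjoint sections. By (C1), over a further cover $B_1$ the resulting pointed curve is induced by a morphism $B_1\to\mathcal M$. Apply $T_2(n-1)$ to the cover $B_1\to\A^{n-1}$ and the morphism
$$ B_1\longrightarrow\mathcal M\times\PP^{n-1}, $$
whose second component is $[1:u_1:\dots:u_{n-1}]$. We obtain a Galois cover $B\to\A^{n-1}$ with group $H$, factoring through $B_1$, and a good compactification $\overline B$ of $(B,H)$ to which this morphism extends. Put
$$ C'=C\times_{B_0}B,\qquad W=V\times_{B_0}B . $$

The scheme $C'$ is smooth and proper over $B$, with connected geometric fibres. So it is a variety, and so is its open subset $W$. Since $B_0\to\A^{n-1}$ is finite and \'etale, $C'$ is a connected component of $C\times_{\A^{n-1}}B$, and $W$ is the corresponding component of $V\times_{\A^{n-1}}B$. The latter scheme is a $(\Gamma\times H)$-torsor over $\A^n$.

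Hence $W\to\A^n$ is a Galois cover factoring through $V$, whose group $G$ is the stabilizer of $W$ in $\Gamma\times H$. The group $G$ acts on $C'$, compatibly with its action on $B$ through $H$, and it permutes the $r$ sections.

\subsection{The stable model}

The morphism $\overline B\to\mathcal M$ gives a stable pointed curve
$$ (\overline C\to\overline B;\ \sigma_1,\dots,\sigma_r) $$
extending $C'\to B$. Take an element of $G$ with image $h\in H$. Over $B$ it defines an isomorphism between $\overline C$ and $h^*\overline C$, once the sections are renumbered. By (C2) this isomorphism extends uniquely over $\overline B$. Thus $G$ acts on $\overline C$.

Let $T\subset\overline C$ be the union of the sections and of the preimage of $\overline B\setminus B$. It is $G$-stable. Since $\overline C$ is smooth over $B$, the function $a$ in a local equation $\xi\eta=a$ of a node vanishes only on $\overline B\setminus B$. So $a$ is a unit times a monomial in local equations of this normal crossings divisor. By (C3), $(\overline C,T)$ is a projective toroidal pair.

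Note that $\overline C\setminus T=W\setminus\{x_0=1\}$, and that both $W$ and $T\cap W$ are smooth.

\subsection{End of the induction step}

Consider the fractional ideals
$$ \mathfrak a_1=(1,u_1,\dots,u_{n-1})\,\OO_{\overline C},\qquad \mathfrak a_2=(x_0-1)^q\,\OO_{\overline C} . $$
The first is invertible because $[1:u_1:\dots:u_{n-1}]$ is a morphism on $\overline B$. The second is principal. Both are generated by $G$-invariant functions and are trivial outside $T$.

Let $Y\to\overline C$ be given by Lemma \ref{le:toroidal}. It is an isomorphism over $W$. Since $W$ is affine, $Y\setminus W$ has pure codimension one. It is contained in the preimage of $T$, so it is a $G$-strict simple normal crossings divisor. Thus $Y$ is a good compactification of $(W,G)$.

Finally, $(\mathfrak a_1+\mathfrak a_2)\OO_Y$ is invertible, so
$$ [1:u_1:\dots:u_{n-1}:(x_0-1)^q] $$
is a morphism $Y\to\PP^n$. On $W$ it is the composition of $W\to\A^n\subset\PP^n$ with the finite morphism $\Phi$ of Lemma \ref{le:family}. By Lemma \ref{le:lift}, $W\to\A^n$ extends to a morphism $Y\to\PP^n$. This proves $T_1(n)$ and completes the proof of Theorem \ref{th:II}. \qed

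\section{Proof of the main Theorem}\label{se:final}

We prove Theorem \ref{th:I} in the following more precise form.

\begin{theo}\label{th:1}
Let a finite group $\Gamma$ act faithfully on a projective variety $X$, and let $Z\subsetneq X$ be a $\Gamma$-stable closed subset. Let $\Sigma$ be a finite set of smooth closed points of $X\setminus Z$ at which $X\to X/\Gamma$ is \'etale. There are a surjection of finite groups $G\to\Gamma$, a smooth projective variety $Y$ with a faithful action of $G$, and an equivariant alteration $\pi:Y\to X$ such that
\begin{enumerate}
\item $k(Y)^G=k(X)^\Gamma$;
\item $\pi$ is finite and \'etale over a dense open set $V$ with $\Sigma\subset V\subset X\setminus Z$;
\item $Y\setminus\pi^{-1}(V)$ is a $G$-stable, $G$-strict simple normal crossings divisor, and $\pi^{-1}(Z)$ is a union of components of it.
\end{enumerate}
\end{theo}

\begin{proof}
We may assume that $n=\dim X\geq1$. Let $\rho:X\to X/\Gamma$ be the quotient. The smooth points of $X\setminus Z$ at which $\rho$ is \'etale form a dense $\Gamma$-stable open set $X^\circ$. Its image is a smooth open subset of $X/\Gamma$. Adding a point of $X^\circ$ if necessary, we assume that $\Sigma\neq\emptyset$.

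Choose an affine open subset $U\subset\rho(X^\circ)$ containing $\rho(\Sigma)$. By the Chinese Remainder Theorem, there are $n$ functions on $U$ forming a regular system of parameters at every point of $\rho(\Sigma)$. As $k$ is perfect, they define a morphism to $\A^n$ which is \'etale at these points. We shrink $U$ around $\rho(\Sigma)$, keeping it affine, so that this morphism is \'etale. Then $V=\rho^{-1}(U)$ is a Galois cover of $U$ with group $\Gamma$.

Apply Theorem \ref{th:II} to $V\to U$ and to the inclusion of $V$ in the blow-up $M$ of $X$ along $Z$. We obtain $W$, $G$, $Y$ and a morphism $\pi:Y\to M\to X$. Galois theory gives the surjection $G\to\Gamma$, the equivariance of $\pi$, and the equalities $k(Y)^G=k(U)=k(X)^\Gamma$.

The variety $W$ is proper over $V$ and dense in $\pi^{-1}(V)$, so $\pi^{-1}(V)=W$. Finally, $\pi^{-1}(Z)$ is the support of a Cartier divisor, and it is contained in $Y\setminus W$.
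\end{proof}

When $\Gamma$ is trivial, $\pi$ induces a birational morphism $Y/G\to X$ which is an isomorphism near $\Sigma$. This proves Theorem \ref{th:I}. The hypothesis that $X$ is projective can also be dropped.

\begin{cor}
Let $X$ be a variety of dimension $n\geq 1$, and let $U\subset X$ be a non-empty affine open subset admitting an \'etale morphism to $\A^n$. There are a smooth quasi-projective variety $Y'$ with an action of a finite group $G$, and proper morphisms
$$ [Y'/G]\longrightarrow Y'/G\longrightarrow X $$
which are isomorphisms over $U$. The complement of $U$ in the smooth Deligne--Mumford stack $[Y'/G]$ is a simple normal crossings divisor.
\end{cor}

\begin{proof}
By Nagata's Theorem and Chow's Lemma \cite{Con}, there are a proper variety $\overline X$ containing $X$ as an open subset, a projective variety $M$, and a morphism $M\to\overline X$ which is an isomorphism over $U$. Apply Theorem \ref{th:II} with $V=U\subset M$, and let $Y'\subset Y$ be the preimage of $X$. As above, the preimage of $U$ is $W$, which is a $G$-torsor over $U$.
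\end{proof}

\end{document}
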